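\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{The Manin--Peyre conjecture for quadrilinear Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a smooth hypersurface of multidegree $(1,1,1,1)$ in $(\PP^1)^4$, defined over $\QQ$. We prove the Manin--Peyre conjecture for $V$: outside an explicit thin set, the number of rational points of anticanonical height at most $B$ is asymptotic to
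\[
c\,B(\log B)^3,
\]
where $c$ is Peyre's constant, and these points equidistribute in the adelic space of $V$. Smoothness is the only hypothesis. The thin set is governed by four curves of genus one, and no proper closed subset can replace it when one of these curves has infinitely many rational points.
\end{abstract}

\section{Introduction}

A quadrilinear form in four pairs of variables is a polynomial
\[
F(x,y,z,w)=\sum_{i,j,k,l\in\{0,1\}}a_{ijkl}\,x_iy_jz_kw_l .
\]
We take the coefficients to be integers, and assume that the hypersurface $V\subset(\PP^1)^4$ defined by $F=0$ is smooth. Then $V$ is a Fano threefold of Picard rank $4$ and degree $24$. These threefolds have three moduli, and they form family 4-1 in the classification of Mori and Mukai \cite{MM}. Represent a point $P\in V(\QQ)$ by primitive vectors $x,y,z,w\in\ZZ^2$ and put
\[
H(P)=\|x\|\,\|y\|\,\|z\|\,\|w\|,
\]
where $\|\cdot\|$ is the Euclidean norm. This is an anticanonical height. How many points have $H(P)\le B$?

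The conjecture of Manin \cite{FMT}, in the form given to it by Peyre \cite{Pe95,Pe03}, predicts $cB(\log B)^3$ points for a specific constant $c$, once a suitable thin set has been removed. We describe the thin set first. For fixed $x$ and $y$, the form $F$ is bilinear in $(z,w)$. Its determinant $\Delta(x,y)$ is quadratic in $y$, with discriminant $D_1(x)$ say. The binary quartic $D_1$ is Cayley's hyperdeterminant of $F(x,\cdot,\cdot,\cdot)$, and it is unchanged if $z$ or $w$ takes the role of $y$; see \cite[\S2.1]{Bh}. Define $D_2(y)$, $D_3(z)$ and $D_4(w)$ in the same way.

\begin{definition}[The thin set]
Let $T$ be the set of points of $V(\QQ)$ for which at least one of $D_1(x)$, $D_2(y)$, $D_3(z)$, $D_4(w)$ is a square. Here zero counts as a square.
\end{definition}

Write $\Ad$ for the adeles of $\QQ$, and $\omega$ for Peyre's Tamagawa measure on $V(\Ad)$ attached to $H$. It is written out in Lemma~\ref{lem:peyre}, where we also check that Peyre's cone constant is $1/12$. We prove the conjecture together with equidistribution.

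\begin{theorem}[Manin--Peyre formula]\label{thm:main}
Let $V\subset(\PP^1)^4$ be any smooth hypersurface of multidegree $(1,1,1,1)$ over $\QQ$. For every continuous function $\phi$ on $V(\Ad)$,
\[
\lim_{B\to\infty}\frac1{B(\log B)^3}\sum_{\substack{P\in V(\QQ)\setminus T\\ H(P)\le B}}\phi(P)=\frac1{12}\int_{V(\Ad)}\phi\,d\omega .
\]
In particular, the number of $P\in V(\QQ)\setminus T$ with $H(P)\le B$ is asymptotic to $cB(\log B)^3$, where $c=\omega(V(\Ad))/12>0$.
\end{theorem}

The choice of height plays no role in this statement.

\begin{corollary}[Other heights]\label{cor:heights}
The Manin--Peyre formula holds on $V(\QQ)\setminus T$ for the height attached to any adelic metric on the anticanonical bundle.
\end{corollary}

The removal of a thin set, on the other hand, is essential. The fibre of $V$ over a point where $D_1(x)$ is a nonzero square is a split del Pezzo surface of degree six, and it carries as many points as $V$ itself, up to a constant. Obstructions of this kind were found by Batyrev and Tschinkel \cite{BT96} and by Browning and Loughran \cite{BL}. A general framework for them is given in \cite{LST}, and the case of Fano threefolds is studied in \cite{Gao}.

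\begin{corollary}[Closed sets do not suffice]\label{cor:closed}
Suppose that one of the genus one curves $s^2=D_i$ has infinitely many rational points. Then every nonempty Zariski open set $V^\circ\subset V$ satisfies
\[
\liminf_{B\to\infty}\frac{\#\{P\in V^\circ(\QQ):H(P)\le B\}}{B(\log B)^3}>c .
\]
\end{corollary}

Most smooth Fano threefolds for which the conjecture is known have a large group of automorphisms. This is so for flag varieties \cite{FMT}, toric varieties \cite{BT98}, equivariant compactifications of vector groups \cite{CLT}, and the spherical threefolds of Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG}. Our threefolds have finite automorphism groups, since a connected group acting on $V$ must fix the four roots of each $D_i$. The circle method treats multiprojective hypersurfaces in many variables, as in Schindler \cite{Sch} and Mignot \cite{Mi}, and diagonal equations, as in Blomer and Br\"udern \cite{BB}. For recent upper bounds in small dimension, see Browning and Verzobio \cite{BV}.

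The closest earlier result is due to Bonolis, Browning and Huang \cite{BBH}. They prove the thin set form of the conjecture for diagonal threefolds of bidegree $(1,2)$ in $\PP^1\times\PP^3$, which lie in family 2-25, under a coprimality condition and a condition at the real place. To our knowledge, the conjecture was not previously known for any member of family 4-1. Our argument is written over $\QQ$, and we do not pursue an error term.

The main inputs are the geometry of numbers in the plane and Burgess's bound for character sums. Two parts of the plan come from earlier work. Following Browning and Heath-Brown \cite{BHB}, we prove an asymptotic formula on most of the range and an upper bound of the correct order on the rest. Following \cite{BBH}, we solve for one variable, read the resulting greatest common divisor as a family of lattice conditions, and average the successive minima. Burgess's bound is also used there. The difficulty in our case is that the common divisor may be far too large for lattice counting in the shortest variable. Section~\ref{sec:strategy} describes how we get around this.

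\subsection{Notation}

Implied constants may depend on $F$ and on $\eps$, which denotes an arbitrarily small positive number that may change from line to line. We write $\tau$ for the divisor function, $\mu$ for the M\"obius function and $|R|$ for the measure of a region $R$. The content of an integer vector, matrix or form is the greatest common divisor of its entries.

We put $\PP_q=\PP^1(\ZZ/q\ZZ)$ and $\psi(q)=\#\PP_q=q\prod_{p\mid q}(1+1/p)$. Every primitive vector has a class in $\PP_q$. If $d\mid q$, then a class modulo $q/d$ has at most $\psi(d)$ lifts modulo $q$.

\section{Setup and local estimates}

Write
\[
F=w\cdot L(x,y,z),\qquad L=(L_0,L_1)=M(x,y)z,\qquad \Delta=\det M,\qquad D=D_1,
\]
where $M$ is a $2\times2$ matrix of bilinear forms. Our hypothesis on $V$ is symmetric, so everything below remains true after permuting the four variables.

\begin{lemma}[Nondegeneracy]\label{lem:geometry}
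Over $\overline\QQ$, the matrix $M$ is nonzero at every point of $\PP^1\times\PP^1$, and $C=\{\Delta=0\}$ is a smooth irreducible curve of genus one. Moreover:
\begin{enumerate}
\item For real $x,y$ we have $\|M(x,y)\|\asymp\|x\|\|y\|$, and the coefficient vector of $\Delta(x,\cdot)$ has length $\asymp\|x\|^2$.
\item For primitive $x,y$, the contents of $M(x,y)$ and $\Delta(x,\cdot)$ divide a fixed positive integer.
\item There are $O(X^\eps)$ primitive $x$ with $\|x\|\le X$ for which $D(x)$ is a square.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $M(x,y)=0$. Then $F$ and its derivatives in $z$ and $w$ vanish at $(x,y,z,w)$ for all $z,w$. The two remaining derivatives, in local coordinates, are bilinear forms in $(z,w)$. They have a common zero, which is a singular point of $V$. This is a contradiction.

At a zero of $\Delta$, the matrix $M$ therefore has rank one. Let $z$ and $w$ span its right and left kernels. Then $\adj M$ is a nonzero multiple of $zw^{t}$, so $d\Delta$ is a nonzero multiple of $w^t(dM)z$. The latter is nonzero because $V$ is smooth at $(x,y,z,w)$. Thus $C$ is a smooth curve of bidegree $(2,2)$, and so it is irreducible of genus one. In particular $\Delta(x,\cdot)$ never vanishes identically.

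Now (1) follows by compactness and (2) by the Nullstellensatz. If $D(x)$ is a square, then $C$ has a rational point above $x$. By the Mordell--Weil theorem and N\'eron's theory of heights, a curve of genus one has $O((\log 2X)^{A})$ rational points of height at most $X$, for some $A$; see \cite[\S4.5]{Se}. This gives (3).
\end{proof}

The set $T$ is thus pulled back from four double covers of $\PP^1$ of genus one. Since $V$ is rational, these covers do not split over $V$, and $T$ is thin.

Let $x,y,z$ be primitive, with $D(x)$ not a square. Then $\Delta(x,y)\ne0$, so $L\neq0$. Let $g=g(x,y,z)$ be the content of $L$. There is exactly one point of $V(\QQ)$ above $(x,y,z)$, and it satisfies
\begin{equation}\label{eq:w}
w=\pm(L_1,-L_0)/g,\qquad \|w\|=\|L\|/g,\qquad g\mid\Delta(x,y).
\end{equation}
The last relation comes from the identity $\adj(M)L=\Delta z$.

\subsection{Peyre's constant}

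By the Lefschetz theorem, the four hyperplane classes $H_1,\dots,H_4$ form a basis of the geometric Picard group, and $-K_V=H_1+\dots+H_4$. The projection $\pr\colon V\to(\PP^1)^3$ which forgets $w$ is an isomorphism over $\{L\ne0\}$. So $V$ is rational over $\QQ$, and Peyre's constant is $\alpha(V)\,\omega(V(\Ad))$, with no Brauer factor.

Identify $\PP^1(\RR)$ with $[0,\pi)$ by the argument. For $\theta\in[0,\pi)^3$, let $\ell(\theta)$ be the value of $\|L\|$ at the corresponding unit vectors. Let $\nu_p$ be the uniform probability measure on $\PP^1(\ZZ_p)^3$. Put $|L|_p=\max(|L_0|_p,|L_1|_p)$, evaluated at primitive vectors.

\begin{lemma}[The predicted constant]\label{lem:peyre}
We have $\alpha(V)=1/12$ and
\[
\pr_*\omega=\frac1{\zeta(2)^3}\,\frac{d\theta}{\ell(\theta)}\times\prod_p\Bigl(1-\frac1p\Bigr)\frac{d\nu_p}{|L|_p}.
\]
\end{lemma}

\begin{proof}
By definition, $\alpha(V)$ is the volume, for $dt_1\,dt_2\,dt_3$, of the slice $t_1+\dots+t_4=1$ of the dual of the effective cone. The classes $H_i$ are effective. So is $H_1+H_2+H_3-H_4$, the class of the divisor $L=0$ on $V$, and so are its permutations. Hence the slice lies in the octahedron
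\[
\{t:\ 0\le t_i\le1/2,\ t_1+\dots+t_4=1\}.
\]
The vertices of this octahedron are the permutations of $(\frac12,\frac12,0,0)$. They are multiples of the classes of the fibres of the six projections to $\PP^1\times\PP^1$. These fibres cover $V$, so the vertices lie in the dual cone. The slice is therefore the whole octahedron, of volume $\frac16-4\cdot\frac1{48}=\frac1{12}$.

Use affine coordinates $x=(1,x'),\dots,w=(1,w')$. The local measure at a place $v$ is
\[
\frac{dx'\,dy'\,dz'}{|\partial F/\partial w'|_v\,\|x\|_v\|y\|_v\|z\|_v\|w\|_v}.
\]
Here $\partial F/\partial w'=L_1$ and $\|w\|_v=\|L\|_v/|L_1|_v$. So this measure is $\|x\|_v\|y\|_v\|z\|_v/\|L\|_v$ times three copies of $dx'/\|x\|_v^2$. The last measure is arc length at the real place, and is uniform with mass $1+1/p$ at $p$. Multiplying by the convergence factors $(1-1/p)^4$ gives the formula.
\end{proof}

\subsection{Congruences}

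For primitive $x$, put
\[
\rho_x(q)=\#\{b\in\PP_q:\Delta(x,b)\equiv0\bmod q\},\qquad \kappa(q)=\sum_{a\in\PP_q}\rho_a(q).
\]
Both functions are multiplicative. Let $\beta(q)=\tau(q)s(q)$, where $s(q)^2$ is the largest square dividing $q$. Summing over the value of $s(q)$ gives
\begin{equation}\label{eq:beta}
\sum_{q\le Q}\beta(q)\ll Q^{1+\eps}.
\end{equation}
Let $S$ consist of $2$, the primes dividing the integer in Lemma~\ref{lem:geometry}(2), and the primes at which $C$ has singular reduction.

\begin{lemma}[Local counts]\label{lem:local}
Let $x,y$ be primitive and let $k\ge1$.
\begin{enumerate}
\item The number of $c\in\PP_q$ with $M(x,y)c\equiv0\bmod q$ is $O(1)$. It is zero unless $q\mid\Delta(x,y)$. It is one if $q\mid\Delta(x,y)$ and $q$ has no prime factor in $S$.
\item We have $\rho_x(p^k)\ll p^{k/2}$ and $\rho_x(q)\ll\beta(q)$. If $p\nmid2D(x)$, then $\rho_x(p^k)=1+\bigl(\frac{D(x)}p\bigr)$.
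\item We have $\kappa(p^k)=p^k(1+O(p^{-1/2}))$ for $p\notin S$, and $\kappa(p^k)\ll p^k$ for $p\in S$. Consequently $\sum_{q\le Q}\kappa(q)/q\ll Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition $q\mid\Delta$ is necessary since $\adj(M)Mc=\Delta c$. Put $M$ in Smith normal form $\operatorname{diag}(e,e')$, where the content $e$ is bounded. The first congruence determines the class of $c$ modulo $q/(q,e)$, which leaves at most $\psi((q,e))$ classes. If $(q,e)=1$ and $q\mid ee'$, then the second congruence is automatic.

(2) Dividing $\Delta(x,\cdot)$ by its content costs a bounded factor, and only at primes in $S$. A primitive quadratic form is a product of two primitive linear forms over the integers of an extension of $\QQ_p$. At a root modulo $p^k$, one of these factors has absolute value at most $p^{-k/2}$. If this happens for the same factor at two primitive vectors, then their determinant is divisible by $p^{\lceil k/2\rceil}$. So there are at most $2p^{\lfloor k/2\rfloor}$ roots, which gives both bounds. The formula is Hensel's lemma.

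(3) For $p\notin S$, use Hasse's bound and Hensel's lemma. Let $p\in S$ and work in affine charts. By smoothness and compactness there is an $h$ such that, for $k>2h$, some partial derivative of $\Delta$ has valuation at most $h$ at each solution modulo $p^k$. Fix the other variable, in one of $p^k$ ways. By Hensel's lemma, each such solution then agrees modulo $p^{k-h}$ with one of at most two $p$-adic roots. Hence $\kappa(p^k)\ll p^k$. Finally, $\kappa(q)/q\ll\prod_{p\mid q}(1+O(p^{-1/2}))\ll\sum_{d\mid q}d^{-1/3}$, and this has bounded mean.
\end{proof}

\section{The decomposition by heights}

We use the symmetry of the problem to order the variables by size. Put
\[
\mathcal V(B)=\{P\in V(\QQ)\setminus T:\ H(P)\le B,\ \|x\|\le\|y\|\le\|z\|\le\|w\|\},
\]
and write $\ell(P)=\|L\|/(\|x\|\|y\|\|z\|)$. A \emph{box} is a product $I=I_1\times I_2\times I_3$ of intervals in $[0,\pi)$. A \emph{class modulo $m$} is the set $U=\prod_pU_p\subset\prod_p\PP^1(\ZZ_p)^3$ of triples with a prescribed reduction in $\PP_m^3$. By Lemma~\ref{lem:peyre},
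\begin{equation}\label{eq:S}
(\pr_*\omega)(I\times U)=\frac{\mathfrak S(U)}{\zeta(2)^3}\int_I\frac{d\theta}{\ell(\theta)},\qquad
\mathfrak S(U)=\prod_p\Bigl(1-\frac1p\Bigr)\int_{U_p}\frac{d\nu_p}{|L|_p}.
\end{equation}

\begin{lemma}[Reduction to one ordering]\label{lem:reduction}
Theorem~\ref{thm:main} follows if these three statements hold for every smooth $V$.
\begin{enumerate}
\item[(a)] Uniformly for $\delta>0$, there are $O(\delta^{1/2}B(\log B)^3)$ points in $\mathcal V(B)$ with $\ell(P)\le\delta$.
\item[(b)] There are $o(B(\log B)^3)$ points in $\mathcal V(B)$ for which two of the four norms are equal.
\item[(c)] If $U$ is a class and $I$ is a box on which $\ell$ is bounded away from zero, then
\[
\#\{P\in\mathcal V(B):\pr(P)\in I\times U\}=\Bigl(\frac{(\pr_*\omega)(I\times U)}{288}+o(1)\Bigr)B(\log B)^3.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_B$ be the counting measure of $\mathcal V(B)$, divided by $B(\log B)^3$. The function $\ell$ is bounded, so (a) shows that $\omega_B$ has bounded mass. A continuous function on $(\PP^1)^3(\Ad)$ is uniformly close to one that is constant on each set of a finite partition into sets $I\times U$. By (a), the small boxes near the zeros of $\ell$ carry little mass. Hence (c) shows that $\pr_*\omega_B$ tends weakly to $\pr_*\omega/288$.

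The space $V(\Ad)$ is compact. Any weak limit point of $\omega_B$ has the same pushforward as $\omega/288$. The adelic points at which $L$ vanishes at some place form a null set for this pushforward, and $\pr$ is injective over the complement. Therefore $\omega_B\to\omega/288$. Adding the $24$ orderings, whose overlaps are negligible by (b), gives the limit $\omega/12$.
\end{proof}

For (c) we decompose further. Fix small $\sigma,\eta>0$. A \emph{cell} is given by three nonnegative integer powers $X,Y,Z$ of $1+\sigma$, and consists of the points with
\[
\|x\|/X,\ \|y\|/Y,\ \|z\|/Z\in[1,1+\sigma).
\]
Write $X=B^{t_1}$, $Y=B^{t_2}$, $Z=B^{t_3}$ and $t_4=1-t_1-t_2-t_3$. The cell is \emph{generic} if $t$ belongs to
\[
\mathcal P_\eta=\{t:\ \min(t_1,\ t_2-t_1,\ t_3-t_2,\ t_4-t_3,\ 1-2t_4)\ge2\eta\}.
\]
The polytope $\mathcal P_0$ is one of the $24$ congruent pieces of the octahedron in Lemma~\ref{lem:peyre}. Thus $\vol\mathcal P_\eta=1/288+O(\eta)$.

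\subsection{Proof strategy}\label{sec:strategy}

By \eqref{eq:w},
\begin{equation}\label{eq:height}
H(P)=\ell(P)\,(\|x\|\|y\|\|z\|)^2/g .
\end{equation}
Inside a cell, the condition $H(P)\le B$ therefore says that $g$ exceeds a threshold $G$ of size about $B^{1-2t_4}$. Our task is to find the upper tail of $g$.

Fix $x$. Divisibility of $L$ by $q$ confines each of $y$ and $z$ to a few lattices of determinant $q$. In a generic cell, $G$ is smaller than $Y^2$ by a power of $B$. So these lattices contain the expected number of points, unless they have an unusually short vector. For such a vector $v$ in the $y$-lattice, a large divisor of $q$ divides $\Delta(x,v)$. This integer is nonzero because $D(x)$ is not a square, and the divisor bound then shows that short vectors are rare.

What remains is a sum of local densities over $x$. The threshold $G$ can be much larger than $X^2$, and then lattice counting in $x$ is useless. But lattice counting does work for $G\le X^{7/4}$. For $G\ge X^{7/4}$, Burgess's bound shows that $G$ times the density hardly depends on $G$, for each individual $x$. We may thus lower $G$ to $X^{7/4}$ before summing over $x$.

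Section~\ref{sec:tools} contains the lattice and character sum estimates. In Section~\ref{sec:upper} we prove an upper bound with no logarithmic loss, which disposes of the nongeneric cells. The generic cells are treated in Section~\ref{sec:generic}.

\section{Lattices and character sums}\label{sec:tools}

For $a\in\PP_q$, let
\[
\Lambda(a)=\{v\in\ZZ^2:\det(v,a)\equiv0\bmod q\}.
\]
This lattice has determinant $q$, and the primitive vectors of $\ZZ^2$ lying in it are those of class $a$. Let $\lambda(a)$ be the length of its shortest nonzero vector, so that $1\le\lambda(a)\ll q^{1/2}$. An \emph{annular sector} is a set
\[
R=\{r(\cos\theta,\sin\theta):1\le r<1+\sigma,\ \theta\in J\},
\]
where $0<\sigma\le1$ and $J\subset[0,\pi)$ is an interval. The first part of the next lemma goes back to Heath-Brown \cite{HB}.

\begin{lemma}[Primitive points]\label{lem:lattice}
Let $a\in\PP_q$.
\begin{enumerate}
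\item A convex set $K$ containing the origin contains $O(1+|K|/q)$ primitive vectors of class $a$.
\item If $R$ is an annular sector and $X\ge1$, then the number of primitive vectors of class $a$ in $XR$ is
\[
\frac{X^2|R|}{\zeta(2)\psi(q)}+O\Bigl((qX)^\eps\frac X{\lambda(a)}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the vectors are all proportional, there are at most two. Otherwise $K$ contains $n$ points of $\Lambda(a)$ which are not collinear, and triangulating their convex hull gives $|K|\ge(n-2)q/2$.

(2) A lattice of determinant $n$ and first minimum $\lambda$ has $t^2|R|/n+O(t/\lambda)$ points in $tR$, for every $t>0$. For $t\ge\lambda/2$ this follows by passing to a reduced basis, in which the boundary of $tR$ has length $O(t/\lambda)$. For $t<\lambda/2$ there are no points, and $t^2/n\ll t/\lambda$.

Now $dv\in\Lambda(a)$ if and only if $v\in\Lambda(a\bmod q/(q,d))$. The first minimum of the latter lattice is at least $\lambda(a)/(q,d)$. By M\"obius inversion, the required number is
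\[
\sum_{d\le2X}\mu(d)\Bigl(\frac{X^2|R|(q,d)}{d^2q}+O\Bigl(\frac{X(q,d)}{d\lambda(a)}\Bigr)\Bigr).
\]
The errors add up to $O(\tau(q)X\log(2X)/\lambda(a))$. Completing the main sum costs $O(\tau(q)X/q)$, and $\sum_d\mu(d)(q,d)/(d^2q)=1/(\zeta(2)\psi(q))$.
\end{proof}

The following lemma says that on average $\lambda$ is nearly as large as it can be. This stays true on the sparse set of roots of $\Delta(x,\cdot)$, provided that the form is irreducible.

\begin{lemma}[Short vectors]\label{lem:short}
We have $\sum_{a\in\PP_q}\lambda(a)^{-1}\ll q^{1/2+\eps}$. If $x$ is primitive and $D(x)$ is not a square, then
\[
\sum_{q\le Q}\ \sum_{\substack{b\in\PP_q\\ \Delta(x,b)\equiv0\bmod q}}\frac1{\lambda(b)}\ll\|x\|^\eps Q^{1/2+\eps}.
\]
\end{lemma}

\begin{proof}
Write a shortest vector of $\Lambda(b)$ as $dv$, with $v$ primitive. Then $(q,d)v\in\Lambda(b)$, so $d\mid q$ by minimality. Also $v$ has class $b$ modulo $q/d$, and $d\|v\|\ll q^{1/2}$. Given $q$, $d$ and $v$, there are at most $\psi(d)\ll d^{1+\eps}$ choices of $b$. Since
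\[
\sum_{d\|v\|\ll Q^{1/2}}\frac1{d\|v\|}\ll\frac{Q^{1/2}}{d^2}
\]
for each $d$, the first bound follows on taking $Q=q$ and summing over $d\mid q$.

In the second sum, $q/d$ divides the nonzero integer $\Delta(x,v)$. So $d$ and $v$ leave $O((Q\|x\|)^\eps)$ choices of $q$. Summing over $d\ll Q^{1/2}$ completes the proof.
\end{proof}

We quote Burgess's bound \cite{Bu} in the following form: every nonprincipal character $\chi$ modulo $q$ satisfies
\begin{equation}\label{eq:burgess}
\sum_{n\le t}\chi(n)\ll t^{1/2}q^{3/16+\eps}.
\end{equation}

\begin{lemma}[Mean values]\label{lem:burgess}
Let $N$ be a nonsquare discriminant and let $\chi=\bigl(\frac N\cdot\bigr)$. Let $f(n)=\prod_pf_p(v_p(n))$, where $f_p(k)\ll p^{k/2}$ for all $p$ and all $k\ge0$. Suppose that
\[
f_p(0)=1+O(p^{-2}),\qquad f_p(k)=1+\chi(p)+O(p^{-1})\quad(k\ge1)
\]
for all $p\nmid N$ outside a fixed finite set. Then there is a number $c_f$ such that, for $t\ge1$,
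\[
\sum_{n\le t}f(n)=c_ft+O\bigl(|N|^{1/8+\eps}t^{2/3}\bigr).
\]
The implied constant depends only on $\eps$, the finite set and the constants in the hypotheses.
\end{lemma}

\begin{proof}
Put $K=|N|^{3/16+\eps}$. For $t,u\ge1$, the hyperbola method, partial summation and \eqref{eq:burgess} give
\[
\sum_{n\le t}(1*\chi)(n)=\sum_{d\le u}\chi(d)\Bigl\lfloor\frac td\Bigr\rfloor+\sum_{e\le t/u}\ \sum_{u<d\le t/e}\chi(d)
=L(1,\chi)t+O(u+Ktu^{-1/2}).
\]
With $u=(Kt)^{2/3}$, the error is $O(|N|^{1/8+\eps}t^{2/3})$. This estimate also holds for $0<t<1$, because $L(1,\chi)\ll|N|^\eps$.

Write $f=1*\chi*h$. The Euler factor of $h$ at $p$ is
\[
(1-p^{-s})(1-\chi(p)p^{-s})\sum_kf_p(k)p^{-ks}.
\]
Expand it in powers of $p^{-s}$ and take absolute values at $s=2/3$. The result is $1+O(p^{-4/3})$ at the primes covered by the second hypothesis, and $O(1)$ at the others. Hence $\sum_n|h(n)|n^{-2/3}\ll|N|^\eps$. Convolving $h$ with the estimate for $1*\chi$ proves the lemma, with $c_f=L(1,\chi)\sum_nh(n)/n$.
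\end{proof}

\section{Estimates on dyadic ranges}\label{sec:upper}

Let $1\le X\le Y\le Z\le W$. Write $\mathcal D(X,Y,Z,W)$ for the set of points of $V(\QQ)$ such that $D(x)$ is not a square and
\[
\|x\|/X,\ \|y\|/Y,\ \|z\|/Z,\ \|w\|/W\in[1,2).
\]
By \eqref{eq:w}, this set is empty unless $W\ll XYZ$. The aim of this section is a bound for it which is valid for all such sizes.

\begin{proposition}\label{prop:upper}
Uniformly for $\delta>0$, the set $\mathcal D=\mathcal D(X,Y,Z,W)$ has $O(\delta^{1/2}XYZW)$ points with $\|L\|\le\delta XYZ$. In particular $\#\mathcal D\ll XYZW$. Moreover,
\[
\#(\mathcal D\cap T)\ll W^\eps\,\frac{XYZW}{X^2}.
\]
\end{proposition}

We first bound the average number of roots of $\Delta(x,\cdot)$. The proof is a simple instance of the comparison described in Section~\ref{sec:strategy}.

\begin{lemma}[Roots on average]\label{lem:roots}
For $X,Q\ge1$,
\[
\sum_x\sum_{q\le Q}\rho_x(q)\ll X^2Q,
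\]
where $x$ runs over primitive vectors with $\|x\|\le2X$ for which $D(x)$ is not a square.
\end{lemma}

\begin{proof}
If $Q\le X^2$, then Lemmas~\ref{lem:lattice}(1) and~\ref{lem:local}(3) bound the sum by
\[
\sum_{q\le Q}\kappa(q)\,O(1+X^2/q)\ll X^2Q .
\]
For $Q\ge X^2$, apply Lemma~\ref{lem:burgess} to $f=\rho_x$ with $N=D(x)\ll X^4$. Its hypotheses hold by Lemma~\ref{lem:local}(2). We obtain
\[
\sum_{q\le Q}\rho_x(q)=c_xQ+O(X^{1/2+\eps}Q^{2/3})=(c_x+O(1))Q .
\]
At $Q=X^2$ both estimates apply, and together they give $\sum_xc_x\ll X^2$. This settles all $Q\ge X^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We always have $0<\|L\|\ll XYZ$. By summing a geometric series, it is enough for the first bound to count points with
\[
\tfrac12\delta XYZ<\|L\|\le\delta XYZ,\qquad\delta\ll1 .
\]
Put $G=\delta XYZ/W$. By \eqref{eq:w} we have $G/4<g\le G$, so we may assume that $G\ge1$. The identity $\adj(M)L=\Delta z$ gives
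\begin{equation}\label{eq:smallDelta}
|\Delta(x,y)|\ll\delta X^2Y^2 .
\end{equation}

\smallskip\noindent\textbf{Step 1 (the vector $z$).}
Fix $x,y,g$. By Lemma~\ref{lem:local}(1), $z$ lies in $O(1)$ classes modulo $g$. It also lies in the convex set where $\|z\|\le2Z$ and $\|Mz\|\le\delta XYZ$. Since $\|M\|\asymp XY$, this set has area $O(\delta Z^2)$. By Lemma~\ref{lem:lattice}(1), the number of $z$ is
\[
\ll1+\frac{\delta Z^2}G\ll\frac{ZW}{XY}.
\]

\smallskip\noindent\textbf{Step 2 (the vector $y$).}
Fix $x,g$. By Lemma~\ref{lem:geometry}(1), we can write $\Delta(x,\cdot)=A\,l_1l_2$ with $|A|\asymp X^2$, where $l_1,l_2$ are complex linear forms of norm one. By \eqref{eq:smallDelta}, one of them is $O(\delta^{1/2}Y)$ at $y$. Taking real or imaginary parts, we see that $y$ lies in one of two strips of width $O(\delta^{1/2}Y)$ centred at the origin. It also lies in one of $\rho_x(g)$ classes modulo $g$. So the number of $y$ is $O(\rho_x(g)(1+\delta^{1/2}Y^2/G))$.

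\smallskip\noindent\textbf{Step 3 (summation).}
By Lemma~\ref{lem:roots}, the number of triples $(x,y,g)$ is $O(X^2(G+\delta^{1/2}Y^2))$. The ordering of the variables gives $G\le\delta XY\le\delta Y^2$. Multiplying by the bound of Step~1, we get $O(\delta^{1/2}XYZW)$, as required.

\smallskip\noindent\textbf{Step 4 (the thin set).}
Fix $x$ and $y$. For each $g\mid\Delta(x,y)$, the vector $z$ lies in $O(1)$ classes modulo $g$, and in the convex set where $\|z\|\le2Z$ and $\|Mz\|\le2gW$. This set has area $O(gZW/(XY))$. Hence there are
\[
\ll W^\eps\Bigl(1+\frac{ZW}{XY}\Bigr)=W^\eps\Bigl(1+\frac{XYZW}{X^2Y^2}\Bigr)
\]
pairs $(z,w)$. This argument used only that $\Delta(x,y)\neq0$. It applies equally if we fix $x$ and $z$, or $x$ and $w$, since the corresponding quadratic forms also have discriminant $D(x)$. In each case the bound is $O(W^\eps XYZW/X^4)$.

At a point of $\mathcal D\cap T$, one of $D_2(y)$, $D_3(z)$, $D_4(w)$ is a square. By Lemma~\ref{lem:geometry}(3), that variable takes $O(W^\eps)$ values. Fixing it and $x$, in $O(W^\eps X^2)$ ways, proves the last assertion.
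\end{proof}

\begin{lemma}[Nongeneric cells]\label{lem:nongeneric}
Statements (a) and (b) of Lemma~\ref{lem:reduction} hold. For $B$ large in terms of $\eta$, the nongeneric cells contain $O(\eta B(\log B)^3)$ points of $\mathcal V(B)$, with an implied constant depending only on $F$.
\end{lemma}

\begin{proof}
Cover $\mathcal V(B)$ by the sets $\mathcal D(X,Y,Z,W)$, where $X,Y,Z,W$ are powers of $2$ with $XYZW\le B$. The sum of $XYZW$ over all these quadruples is $O(B(\log B)^3)$. Over those with two equal entries it is $O(B(\log B)^2)$. So Proposition~\ref{prop:upper} gives (a) and (b).

For fixed $X,Y,Z$, the sum over $W$ contributes $O(\min(B,(XYZ)^2))$, because $W\ll XYZ$. The triples with $(XYZ)^2\le B$ thus contribute $O(B(\log B)^2)$ in total. Every other triple that occurs has its vector $t$ in $\mathcal P_0$, since $Z\le W\le B/(XYZ)$. If it meets a nongeneric cell, then $t$ is within $O(\eta+1/\log B)$ of the boundary of $\mathcal P_0$. There are $O(\eta(\log B)^3)$ such triples, and each contributes $O(B)$.
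\end{proof}

\section{Estimates on generic cells}\label{sec:generic}

Fix $\eta>0$, a class $U$ modulo $m$, and annular sectors $R_1,R_2,R_3$. In this section, implied constants may depend on these data. Let $\mathcal N(G)$ be the number of triples of primitive vectors
\[
(x,y,z)\in XR_1\times YR_2\times ZR_3
\]
which lie in $U$, have $D(x)$ not a square, and satisfy $g(x,y,z)>G$.

\begin{proposition}[The tail of the common divisor]\label{prop:tail}
Suppose that
\[
B^\eta\le X\le Y\le Z\le B,\qquad B^\eta\le G\le B^{-\eta}Y^2 .
\]
Then
\[
\mathcal N(G)=\Bigl(\frac{\mathfrak S(U)\,|R_1||R_2||R_3|}{\zeta(2)^3}+O(B^{-\eta/13})\Bigr)\frac{X^2Y^2Z^2}G .
\]
\end{proposition}

We compare $\mathcal N(G)$ with a local model. Give $\Omega=\prod_p\PP^1(\ZZ_p)$ its uniform probability measure. Let $x$ be a primitive vector in the class prescribed by $U$. For random $(y,z)\in\Omega^2$, define
\[
\gamma_x(q)=\operatorname{Prob}\bigl((x,y,z)\in U,\ q\mid L\bigr),\qquad
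\Phi_x(G)=\operatorname{Prob}\bigl((x,y,z)\in U,\ g>G\bigr),
\]
where now $g=\prod_p|L|_p^{-1}$. Define $\gamma(q)$ and $\Phi(G)$ in the same way, with $(x,y,z)$ random in $\Omega^3$. Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:gamma}
\gamma_x(q),\ \gamma(q)\ll\beta(q)/q^2 .
\end{equation}
By \eqref{eq:beta} these are summable, so $g$ is almost surely finite. Put
\[
u(q)=\sum_{e\mid q,\ e>G}\mu(q/e).
\]
Then $\mathbf 1_{g>G}=\sum_{q\mid g}u(q)$. Also $|u(q)|\le\tau(q)$, and $u(q)=0$ for $q\le G$. Hence
\begin{equation}\label{eq:Phi}
\Phi_x(G)=\sum_{q>G}u(q)\gamma_x(q),\qquad\Phi(G)=\sum_{q>G}u(q)\gamma(q),
\end{equation}
and both series converge absolutely. We sum over $y,z$ in Section~\ref{sec:long} and over $x$ in Section~\ref{sec:short}.

\subsection{The long variables}\label{sec:long}

\begin{lemma}\label{lem:long}
Under the hypotheses of Proposition~\ref{prop:tail}, let $x\in XR_1$ be primitive and in the prescribed class, with $D(x)$ not a square. Its contribution to $\mathcal N(G)$ is
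\[
\frac{Y^2Z^2|R_2||R_3|}{\zeta(2)^2}\,\Phi_x(G)+O\Bigl(B^{-\eta/3}\,\frac{Y^2Z^2}G\Bigr).
\]
\end{lemma}

\begin{proof}
Let $A(q)$ count the primitive $(y,z)\in YR_2\times ZR_3$ with $(x,y,z)\in U$ and $q\mid L$. The contribution of $x$ is $\sum_{q>G}u(q)A(q)$. Put $K=Y^2Z^2|R_2||R_3|/\zeta(2)^2$ and $Q=GB^{\eta/2}$, so that $Q\le Y^2\le Z^2$.

\smallskip\noindent\textbf{Step 1 (moduli $q>Q$).}
For each $y$, the modulus $q$ divides the nonzero integer $\Delta(x,y)$, so it takes $O(B^\eps)$ values. For each value there are $O(1+Z^2/Q)$ vectors $z$, by Lemmas~\ref{lem:local}(1) and~\ref{lem:lattice}(1). Therefore
\[
\sum_{q>Q}|u(q)|A(q)\ll B^\eps Y^2Z^2/Q .
\]
By \eqref{eq:beta} and \eqref{eq:gamma}, the same bound holds for $K\sum_{q>Q}|u(q)|\gamma_x(q)$. Both are acceptable.

\smallskip\noindent\textbf{Step 2 (moduli $q\le Q$).}
Let $q'$ be the least common multiple of $q$ and $m$. Let $\mathcal E(q)$ be the set of $(b,c)\in\PP_{q'}^2$ which reduce to the prescribed classes modulo $m$ and satisfy $q\mid L(x,b,c)$. Then
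\[
\gamma_x(q)=\frac{\#\mathcal E(q)}{\psi(q')^2},\qquad A(q)=\sum_{(b,c)\in\mathcal E(q)}n_2(b)\,n_3(c),
\]
where $n_2(b)$ and $n_3(c)$ count primitive vectors of the given classes in $YR_2$ and $ZR_3$. Lemma~\ref{lem:lattice}(1) gives $n_2(b)\ll Y^2/q$. Use Lemma~\ref{lem:lattice}(2) to replace first $n_3(c)$, and then $n_2(b)$, by its main term. This yields
\[
A(q)-K\gamma_x(q)\ll\frac{B^\eps}q\sum_{(b,c)\in\mathcal E(q)}\Bigl(\frac{Y^2Z}{\lambda(c)}+\frac{YZ^2}{\lambda(b)}\Bigr).
\]

Reducing $b$ modulo $q$ can only decrease $\lambda(b)$. By Lemma~\ref{lem:local}(1), the reduction is a root of $\Delta(x,\cdot)$, and each root arises from $O(1)$ pairs in $\mathcal E(q)$. The same holds for $c$, with the roles of $y$ and $z$ exchanged; the quadratic form in that case also has discriminant $D(x)$. We may thus apply Lemma~\ref{lem:short} on each dyadic range of $q$, and obtain
\[
\sum_{G<q\le Q}|u(q)|\,|A(q)-K\gamma_x(q)|\ll B^\eps\,\frac{YZ^2}{G^{1/2}}=B^\eps\,\frac{G^{1/2}}Y\cdot\frac{Y^2Z^2}G .
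\]
Since $G^{1/2}/Y\le B^{-\eta/2}$, the lemma follows from \eqref{eq:Phi}.
\end{proof}

\subsection{The short variable}\label{sec:short}

The next lemma imposes no relation between $X$ and $G$.

\begin{lemma}\label{lem:shortvar}
Let $X,G\ge1$. Then
\[
G\sum_x\Phi_x(G)=X^2\Bigl(\frac{\mathfrak S(U)|R_1|}{\zeta(2)}+O\bigl(X^{-1/13}+G^{-1/3}\bigr)\Bigr),
\]
where $x$ runs over the primitive vectors of $XR_1$ in the prescribed class for which $D(x)$ is not a square.
\end{lemma}

\begin{proof}
Call a prime \emph{good} if it is not in $S$ and does not divide $m$.

\smallskip\noindent\textbf{Step 1 (the local model).}
Put $f(n)=n^2\operatorname{Prob}((x,y,z)\in U,\ g=n)$, with all three variables random. Then $f(n)=\prod_pf_p(v_p(n))$, where
\[
f_p(k)=p^{2k}\,\nu_p\bigl(U_p\cap\{|L|_p=p^{-k}\}\bigr).
\]
For good $p$ and $k\ge1$, Lemma~\ref{lem:local} gives
\[
\nu_p(p^k\mid L)=\kappa(p^k)/\psi(p^k)^3=p^{-2k}(1+O(p^{-1/2})).
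\]
So $f_p(0)=1+O(p^{-2})$ and $f_p(k)=1+O(p^{-1/2})$ for $k\ge1$. At the other primes $f_p(k)\ll1$. It follows that $f=1*h$ with $\sum_n|h(n)|n^{-2/3}<\infty$. Moreover,
\[
\sum_n\frac{h(n)}n=\prod_p\Bigl(1-\frac1p\Bigr)\sum_{k\ge0}\frac{f_p(k)}{p^k}=\mathfrak S(U).
\]
This product converges absolutely and has positive factors. Hence $\sum_{n\le t}f(n)=\mathfrak S(U)t+O(t^{2/3})$, and partial summation gives
\begin{equation}\label{eq:model}
\Phi(G)=\sum_{n>G}\frac{f(n)}{n^2}=\frac{\mathfrak S(U)}G+O(G^{-4/3}).
\end{equation}

\smallskip\noindent\textbf{Step 2 (the case $G\le X^{7/4}$).}
By \eqref{eq:beta}, \eqref{eq:gamma} and \eqref{eq:Phi}, we have $\Phi_x(G)\ll G^{-1+\eps}$ for every $x$. By Lemma~\ref{lem:geometry}(3), we may therefore add the vectors with $D(x)$ a square to the sum, at a cost $O(X^\eps/G)$.

The density $\gamma_x(q)$ depends only on the class of $x$ modulo $q'=\operatorname{lcm}(q,m)$. Split the enlarged sum into these classes and apply Lemma~\ref{lem:lattice}(2). With \eqref{eq:gamma} and the first bound of Lemma~\ref{lem:short}, this gives
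\[
\sum_x\gamma_x(q)=\frac{X^2|R_1|}{\zeta(2)}\,\gamma(q)+O\bigl(X^{1+\eps}\beta(q)q^{-3/2+\eps}\bigr).
\]
Multiply by $u(q)$ and sum over $q>G$. By \eqref{eq:beta} and \eqref{eq:Phi},
\[
\sum_x\Phi_x(G)=\frac{X^2|R_1|}{\zeta(2)}\,\Phi(G)+O\bigl(X^{1+\eps}G^{-1/2}\bigr).
\]
The error is $O(X^{15/8+\eps}/G)$. So \eqref{eq:model} proves the lemma in this case.

\smallskip\noindent\textbf{Step 3 (the case $G>X^{7/4}$).}
Fix $x$ with $D(x)$ not a square, and let $\chi=\bigl(\frac{D(x)}\cdot\bigr)$. Define $f$ and $f_p$ as in Step~1, but with only $y$ and $z$ random. By Lemma~\ref{lem:local}, $f_p(k)\ll p^{k/2}$ for all $p$ and $k$. If $p$ is good and $p\nmid D(x)$, then for $k\ge1$ the probability that $p^k\mid L$ is exactly $(1+\chi(p))/\psi(p^k)^2$. Thus
\[
f_p(0)=1+O(p^{-2}),\qquad f_p(k)=1+\chi(p)+O(p^{-1})\quad(k\ge1).
\]
Lemma~\ref{lem:burgess} applies with $N=D(x)\ll X^4$. After partial summation it gives a number $c_x$ with
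\[
t\,\Phi_x(t)=c_x+O\bigl(X^{1/2+\eps}t^{-1/3}\bigr)\qquad(t\ge1).
\]
Take $t=G$ and $t=G_0=X^{7/4}$, and subtract. The constant $c_x$ cancels, leaving
\[
G\,\Phi_x(G)=G_0\,\Phi_x(G_0)+O(X^{-1/12+\eps}).
\]
Summing over $x$ and applying Step~2 at $G_0$ completes the proof.
\end{proof}

Proposition~\ref{prop:tail} follows on summing Lemma~\ref{lem:long} over $x$ and inserting Lemma~\ref{lem:shortvar}.

\section{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:reduction} and~\ref{lem:nongeneric}, only statement (c) remains. Fix $I$ and $U$ as in that statement, and fix small $\sigma,\eta>0$. Cut $I$ into boxes $J=J_1\times J_2\times J_3$ with sides at most $\sigma$. On each of them $\ell=(1+O(\sigma))\ell_J$ for a constant $\ell_J>0$. Here and below, the constants in $O(\sigma)$ depend only on $F$ and $I$.

Consider one generic cell and one box $J$. Let $R_i$ be the annular sector over $J_i$, so that $|R_i|=(1+O(\sigma))\sigma|J_i|$. Put
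\[
G=\ell_J(XYZ)^2/B=\ell_JB^{1-2t_4}.
\]
Since the cell is generic and $1-2t_4-2t_2=(t_1-t_2)+(t_3-t_4)$, we have
\[
B^{2\eta}\ll G\ll B^{-4\eta}Y^2 .
\]
For large $B$, Proposition~\ref{prop:tail} therefore applies at every threshold between $G/2$ and $GB^\eta$.

By \eqref{eq:height}, the condition $H(P)\le B$ compares $g$ with a quantity $(1+O(\sigma))G$. So the number of points in the cell with $\pr(P)\in J\times U$, with $D(x)$ not a square and with $H(P)\le B$ lies between two values $\mathcal N((1+O(\sigma))G)$. By Proposition~\ref{prop:tail} it equals
\begin{equation}\label{eq:cell}
(1+O(\sigma)+o(1))\,\frac{\mathfrak S(U)}{\zeta(2)^3}\,\frac{|J|}{\ell_J}\,\sigma^3B,
\end{equation}
uniformly over the generic cells.

Next we check that almost all of these points belong to $\mathcal V(B)$. The inequalities $\|x\|\le\|y\|\le\|z\|$ hold throughout a generic cell when $B$ is large. If $\|w\|<\|z\|$, then \eqref{eq:w} gives $g\gg XY\gg GB^{2\eta}$. There are at most $\mathcal N(GB^\eta)\ll B^{1-\eta}$ such points. Among the rest, Proposition~\ref{prop:upper} shows that $O(B^{1+\eps}/X^2)=O(B^{1-\eta})$ lie in $T$. Hence \eqref{eq:cell} also counts the points of $\mathcal V(B)$ in the cell with $\pr(P)\in J\times U$.

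The number of generic cells is $(1+O(\sigma)+o(1))\vol(\mathcal P_\eta)\,\sigma^{-3}(\log B)^3$. Sum \eqref{eq:cell} over these cells and over the boxes $J$. Using \eqref{eq:S}, and Lemma~\ref{lem:nongeneric} for the remaining cells, we find that
\[
\frac{\#\{P\in\mathcal V(B):\pr(P)\in I\times U\}}{B(\log B)^3}
=(1+O(\sigma))\vol(\mathcal P_\eta)\,(\pr_*\omega)(I\times U)+O(\eta)+o(1).
\]
Let $B\to\infty$, and then let $\sigma,\eta\to0$. As $\vol\mathcal P_0=1/288$, this is statement (c). The constant $c$ is positive by Step~1 of Lemma~\ref{lem:shortvar}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heights}]
The new height is $\phi H$ for a positive continuous function $\phi$ on $V(\Ad)$, and its Tamagawa measure is $\phi^{-1}\omega$. Partition $V(\Ad)$ into finitely many sets with $\omega$-null boundary, on each of which $\phi$ is nearly constant. Theorem~\ref{thm:main} applies to each set, with $B$ divided by the upper or lower bound of $\phi$ there. Refining the partition gives the leading constant $\frac1{12}\int\phi^{-1}\,d\omega$, which is Peyre's constant for $\phi H$.
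\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The adelic points of $V\setminus V^\circ$ form a closed $\omega$-null set. By Theorem~\ref{thm:main}, the set $V^\circ(\QQ)\setminus T$ still has $(c+o(1))B(\log B)^3$ points of height at most $B$. It suffices to find $\gg B(\log B)^3$ further points in $V^\circ(\QQ)\cap T$.

We may take $i=1$. Choose $x$ such that $D(x)$ is a nonzero square and the fibre $\Sigma$ of $V$ over $x$ meets $V^\circ$. All rational points of $\Sigma$ lie in $T$. After a rational change of the variable $y$, the form $\Delta(x,\cdot)$ is a nonzero multiple of $y_0y_1$. Then $M=y_0M_0+y_1M_1$, where $M_0,M_1$ have rank one, with independent images and independent kernels. After changes of $z$ and $w$, the equation of $\Sigma$ becomes
\[
y_0z_0w_0+y_1z_1w_1=0 .
\]
This is the split toric del Pezzo surface of degree six, and $H$ restricts to an anticanonical height on it.

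By the theorem of Batyrev and Tschinkel \cite{BT98}, the open torus of $\Sigma$ has $\gg B(\log B)^3$ rational points of height at most $B$. An irreducible curve meeting the torus is not one of the six lines. It therefore has anticanonical degree at least two, and has $O(B)$ such points; see \cite[\S9.7]{Se}. So the finitely many curves in $\Sigma\setminus V^\circ$ are negligible, and the corollary follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT96} V.~V. Batyrev and Y.~Tschinkel. Rational points on some Fano cubic bundles. \emph{C. R. Acad. Sci. Paris S\'er. I} 323 (1996), 41--46.

\bibitem{BT98} V.~V. Batyrev and Y.~Tschinkel. Manin's conjecture for toric varieties. \emph{J. Algebraic Geom.} 7 (1998), 15--53.

\bibitem{Bh} M.~Bhargava. Higher composition laws I. \emph{Ann. of Math.} 159 (2004), 217--250.

\bibitem{BB} V.~Blomer and J.~Br\"udern. Counting in hyperbolic spikes: the diophantine analysis of multihomogeneous diagonal equations. \emph{J. reine angew. Math.} 737 (2018), 255--300.

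\bibitem{BBDG} V.~Blomer, J.~Br\"udern, U.~Derenthal and G.~Gagliardi. The Manin--Peyre conjecture for smooth spherical Fano threefolds. \emph{Selecta Math.} 30 (2024), Paper No.~69.

\bibitem{BBH} D.~Bonolis, T.~Browning and Z.~Huang. Density of rational points on some quadric bundle threefolds. \emph{Math. Ann.} 390 (2024), 4123--4207.

\bibitem{BHB} T.~Browning and D.~R. Heath-Brown. Density of rational points on a quadric bundle in $\PP^3\times\PP^3$. \emph{Duke Math. J.} 169 (2020), 3099--3165.

\bibitem{BL} T.~Browning and D.~Loughran. Varieties with too many rational points. \emph{Math. Z.} 285 (2017), 1249--1267.

\bibitem{BV} T.~Browning and M.~Verzobio. Towards linear growth for biprojective hypersurfaces of small dimension. arXiv:2610.13163.

\bibitem{Bu} D.~A. Burgess. On character sums and $L$-series. II. \emph{Proc. London Math. Soc.} 13 (1963), 524--536.

\bibitem{CLT} A.~Chambert-Loir and Y.~Tschinkel. On the distribution of points of bounded height on equivariant compactifications of vector groups. \emph{Invent. Math.} 148 (2002), 421--452.

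\bibitem{FMT} J.~Franke, Y.~I. Manin and Y.~Tschinkel. Rational points of bounded height on Fano varieties. \emph{Invent. Math.} 95 (1989), 421--435.

\bibitem{Gao} R.~Gao. The geometric exceptional set for Fano threefolds. arXiv:2610.23024.

\bibitem{HB} D.~R. Heath-Brown. Diophantine approximation with square-free numbers. \emph{Math. Z.} 187 (1984), 335--344.

\bibitem{LST} B.~Lehmann, A.~K. Sengupta and S.~Tanimoto. Geometric consistency of Manin's conjecture. \emph{Compos. Math.} 158 (2022), 1375--1427.

\bibitem{Mi} T.~Mignot. Points de hauteur born\'ee sur les hypersurfaces lisses des vari\'et\'es toriques. Cas g\'en\'eral. arXiv:1802.02832.

\bibitem{MM} S.~Mori and S.~Mukai. Classification of Fano 3-folds with $B_2\ge2$. \emph{Manuscripta Math.} 36 (1981), 147--162.

\bibitem{Pe95} E.~Peyre. Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano. \emph{Duke Math. J.} 79 (1995), 101--218.

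\bibitem{Pe03} E.~Peyre. Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa. \emph{J. Th\'eor. Nombres Bordeaux} 15 (2003), 319--349.

\bibitem{Sch} D.~Schindler. Manin's conjecture for certain biprojective hypersurfaces. \emph{J. reine angew. Math.} 714 (2016), 209--250.

\bibitem{Se} J.-P. Serre. \emph{Lectures on the Mordell--Weil Theorem}. Third edition, Vieweg, 1997.

\end{thebibliography}

\end{document}
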